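\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\newtheorem*{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\nR}{\mathbb R}
\newcommand{\nS}{\mathbb S}
\newcommand{\Lg}{\mathscr L_g}
\newcommand{\R}{\mathrm R}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dW}{\dot W^{1,2}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\allowdisplaybreaks

\title{The Yamabe problem for metrics\\ of critical Sobolev regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

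\begin{abstract}
We solve the Yamabe problem on every closed manifold of dimension $n\ge3$ for Riemannian metrics of class $L^\infty\cap W^{1,n}$. This includes all $W^{2,q}$ metrics with $q>\frac n2$ and answers a question of Avalos, Cogo and Royo Abrego, who treated orientable 3-manifolds with $q>3$. We also show that the Yamabe invariant reaches that of the round sphere only if the metric is conformal to it. The exponent is optimal: existence fails for continuous metrics whose derivatives lie in weak $L^n$.
\end{abstract}

\tableofcontents

\section{Introduction}

Metrics with only a few weak derivatives occur as initial data in general relativity and as limits in scalar curvature geometry, and one would like to know how much regularity the classical existence theorems really need. Here we determine this, within the scale of Sobolev spaces, for the Yamabe problem. Throughout, $M$ is a smooth, closed, connected manifold of dimension $n\ge3$. Our starting point is the following question of R.~Avalos, A.~Cogo and A.~Royo Abrego \cite{ACR1}.

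\begin{question}
Is every $W^{2,q}$-Riemannian metric on $M$ with $q>\frac n2$ conformal to a $W^{2,q}$-Riemannian metric of constant scalar curvature?
\end{question}

The metric $u^{4/(n-2)}g$ has constant scalar curvature $\lambda$ precisely when
\begin{equation}\label{yamabe}
\Lg u\doteq-a_n\Delta_gu+\R_gu=\lambda u^{2^*-1},\qquad a_n\doteq4\,\frac{n-1}{n-2},\quad 2^*\doteq\frac{2n}{n-2}.
\end{equation}
Solutions are sought as minimizers for the \emph{Yamabe invariant}
\[
\lambda(M,g)\doteq\inf_{0\ne u\in W^{1,2}(M)}\frac{E_g(u)}{\|u\|_{2^*}^2},\qquad E_g(u)\doteq\int_M\bigl(a_n|du|_g^2+\R_gu^2\bigr)\,d\mu_g .
\]
We write $\Lambda\doteq\lambda(\nS^n)$. For smooth metrics, Yamabe, Trudinger and Aubin \cite{Yam,Tru,Aub} showed that a minimizer exists if $\lambda(M,g)<\Lambda$. Aubin and Schoen \cite{Aub,Sch} proved this inequality for all conformal classes except the round one; see \cite{LP}.

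For rough metrics, the first half of this program is known in good generality. D.~Maxwell \cite{Max} solved the non-positive case for $H^s$ metrics with $s>\frac n2$, and H.~Zhang \cite{Zha} obtained minimizers for $W^{1,s}$ metrics with $s>n$ under the hypothesis $\lambda(M,g)<\Lambda$. Much less is known about the strict inequality. F.~Madani \cite{Mad} considered $W^{2,q}$ metrics with $q>n$ that are smooth near some point. In \cite{ACR1} the Question is answered for orientable 3-manifolds and $q>3$. The recent work \cite{ACR2} reaches $q>2$, again on orientable 3-manifolds, provided that the Cotton tensor is in $L^q$; it also records that the problem is open in higher dimensions. On singular spaces minimizers can fail to exist \cite{Via,AM}.

\subsection{Main results}
We call a measurable Riemannian metric \emph{admissible} if in every chart
\[
g_{ij}\in L^\infty_\loc\cap W^{1,n}_\loc,\qquad g^{ij}\in L^\infty_\loc .
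\]
Such a metric need not be continuous, and its scalar curvature is a distribution. All the Sobolev classes mentioned above consist of admissible metrics.

\begin{lettertheorem}\label{thmA}
Let $g$ be an admissible metric on $M$. Then $\lambda(M,g)$ is attained by a positive function $u\in W^{1,2}(M)$ with $\log u\in W^{1,n}(M)$, which solves \eqref{yamabe} weakly with $\lambda=\lambda(M,g)$. Moreover:
\begin{enumerate}
\item[$(i)$] if $g\in W^{1,s}$ with $n<s<\infty$, then $\log u\in W^{1,s}(M)$;
\item[$(ii)$] if $g\in W^{k,q}$ with $k\ge2$ and $\frac n2<q<\infty$, then $\log u\in W^{k,q}(M)$.
\end{enumerate}
In both cases $u^{4/(n-2)}g$ is a metric of constant scalar curvature and of the same class as $g$.
\end{lettertheorem}

Item $(ii)$ answers the Question in all dimensions, with no orientability assumption. For a general admissible metric we do not assert that $\log u$ is bounded. The main work lies in the following rigidity statement.

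\begin{lettertheorem}\label{thmB}
Every admissible metric on $M$ satisfies $\lambda(M,g)\le\Lambda$. If equality holds, then the infimum is attained, and there are $\phi\in W^{1,n}(M)$ and a homeomorphism $\Psi:M\to\nS^n$, of class $W^{1,r}$ for all $r<\infty$, such that $\Psi^*g_{\nS^n}=e^{-2\phi}g$.
\end{lettertheorem}

The exponents cannot be lowered, even for continuous metrics with a single singular point.

\begin{lettertheorem}\label{thmC}
Consider continuous metrics $g$ which are smooth away from one point $p$, have first derivatives in $L^{n,\infty}$, and belong to $W^{1,s}$ for all $s<n$ and to $W^{2,q}$ for all $q<\frac n2$.
\begin{enumerate}
\item[$(i)$] Every $M$ carries such a metric for which \eqref{yamabe} has no positive solution in $C^\infty(M\setminus\{p\})\cap L^{2^*}(M)$, whatever the value of $\lambda$.
\item[$(ii)$] For each $\mu\in(0,\Lambda)$ there is such a metric on $\nS^n$ for which $\lambda(\nS^n,g)=\mu$ is not attained.
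\end{enumerate}
\end{lettertheorem}

The restrictions in \cite{ACR1} come from the need to expand the conformal Green function far enough to read off a mass. Positive mass theorems are available for rough metrics \cite{LL,Haf}, even in the class $L^\infty\cap W^{1,n}$ \cite{LLS}, but they presuppose a decay at infinity that decompactification does not provide. We do not expand the Green function. Instead we assume $\lambda(M,g)\ge\Lambda$ and argue in three steps.

First, we send an almost arbitrary point to infinity and show that \emph{the sharp Sobolev inequality itself forces the missing decay}: in suitable coordinates, the derivatives of the metric are square integrable. We use the gauge of Dirac \cite{Dir}, after a Lipschitz truncation of the metric. The underlying second variation argument is related to the test functions of S.~Brendle \cite{Bre} for smooth metrics.

Second, square integrability suffices to define the mass variationally, in the spirit of \cite{Bar,HH}. The Sobolev inequality makes this mass non-positive, while the smooth positive mass theorem makes it non-negative for all nearby metrics. As in the rigidity argument of Schoen and Yau \cite{SY79}, we obtain a conformal Ricci-flat metric on the punctured manifold.

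Third, we compare the Ricci-flat metrics that belong to different punctures. Their ratios turn out to be powers of Euclidean distance functions, which yields $\Psi$ with no regularity theory for Einstein metrics. The computation is a low-regularity form of the fact that Einstein scales correspond to parallel tractors \cite{BEG}.

Unlike the solution of the smooth problem, our proof uses the positive mass theorem for smooth metrics in every dimension (Theorem~\ref{pmt}). For $n\ge8$ it therefore relies on \cite{SY22} or \cite{BW}.

\subsection{Outline of the paper}
Section~\ref{s2} fixes notation and states the results that we quote. Section~\ref{s3} contains a regularity result, the coordinates at infinity and the second variation estimate. The first two steps above are carried out in Section~\ref{s4}. Theorems~\ref{thmA} and~\ref{thmB} are proved in Section~\ref{s5}, and Theorem~\ref{thmC} in Section~\ref{s6}.

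\section{Preliminaries}\label{s2}

We write $\|\cdot\|_r$ for $L^r$ norms, $n'=\frac n{n-1}$ and $\langle y\rangle=(1+|y|^2)^{1/2}$. The Euclidean metric is $\delta$ and the identity matrix is $I$. On $\nR^n$, or on a manifold with a Euclidean end, $\dW$ is the space of $v\in L^{2^*}$ with $dv\in L^2$, normed by $\|dv\|_2$. The space $C_c^\infty$ is dense in it.

\subsection{Curvature of admissible metrics}
Fix a smooth background metric $b$ and let $\Gamma=\nabla^g-\nabla^b$. For smooth $g$ one has $\R_g=\Div_gV+F$, where
\[
V^k=g^{ij}\Gamma^k_{ij}-g^{ik}\Gamma^j_{ij},\qquad
F=g^{ij}\bigl(\Ric^b_{ij}+\Gamma^k_{il}\Gamma^l_{jk}-\Gamma^k_{ij}\Gamma^l_{kl}\bigr).
\]
For admissible $g$ we have $V\in L^n_\loc$ and $F\in L^{n/2}_\loc$, and following \cite{LL} we define
\begin{equation}\label{energy}
E_g(u)\doteq\int\bigl(a_n|du|_g^2-2u\,du(V)+Fu^2\bigr)\,d\mu_g .
\end{equation}
The associated bilinear form $E_g(\cdot,\cdot)$ defines $\Lg$. Multiplication by an $L^n$ function is compact from $W^{1,2}$, or $\dW$, to $L^2$. Hence on $M$ the last two terms of \eqref{energy} define a compact bilinear form, and $E_g(u)\ge c\|du\|_2^2-C\|u\|_2^2$.

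Locally, an admissible metric is the limit, almost everywhere and in $W^{1,n}$, of uniformly elliptic smooth metrics. Along such a sequence $V$ converges in $L^n$ and $F$ in $L^{n/2}$, so smooth identities pass to the limit. In particular, for compactly supported $u$, the number $E_g(u)$ does not depend on $b$, and
\begin{equation}\label{conf}
E_{\psi^{4/(n-2)}g}(u)=E_g(\psi u)\qquad\text{if }\log\psi\in L^\infty_\loc\cap W^{1,n}_\loc .
\end{equation}
It is also invariant under $C^1$ diffeomorphisms of class $W^{2,n}_\loc$, as one sees by approximating these too.

For $\phi\in W^{1,n}_\loc$, Trudinger's inequality gives $e^\phi\in L^r_\loc$ for all $r<\infty$ and $e^\phi\in W^{1,r}_\loc$ for all $r<n$, with continuous dependence on $\phi$. The space $W^{-1,n}_\loc$ contains $L^{n/2}_\loc$ and is stable under multiplication by $L^\infty_\loc\cap W^{1,n}_\loc$. It therefore contains the Schouten tensor $P_g=\frac1{n-2}\bigl(\Ric_g-\frac{\R_g}{2(n-1)}g\bigr)$, as well as
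\begin{equation}\label{schouten}
P_g[\phi]\doteq P_g+\nabla^2\phi+d\phi\otimes d\phi-\tfrac12|d\phi|_g^2\,g .
\end{equation}
For smooth data, $P_g[\phi]$ is the Schouten tensor of $e^{-2\phi}g$.

\subsection{Unimodular metrics and bubbles}
On a domain of $\nR^n$ take $b=\delta$. Let $g$ be uniformly elliptic with $\det g=1$, and write $g^{-1}=I+H$. Then $\Gamma^j_{ij}=0$, and
\begin{equation}\label{unimod}
V^k=-\partial_jH^{jk},\qquad F=F_2(H)+O(|H||\partial H|^2),\qquad \tr H=\tfrac12|H|^2+O(|H|^3),
\end{equation}
where $F_2(H)\doteq-\frac14|\partial H|^2+\frac12\partial_lH^{ik}\partial_kH^{il}$.

Let $U(y)\doteq\langle y\rangle^{2-n}$, $\kappa\doteq4n(n-1)$ and $\omega\doteq\int U^{2^*}dy$. Then $-a_n\Delta U=\kappa U^{2^*-1}$ and $\Lambda=\kappa\omega^{2/n}$. The metric $U^{4/(n-2)}\delta$ is round with sectional curvature $4$. Differentiation gives
\begin{equation}\label{bubble}
a_n\,\partial_iU\partial_jU-\partial_i\partial_j(U^2)=2(n-2)\langle y\rangle^{2-2n}\delta_{ij}.
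\end{equation}

\subsection{Results from the literature}
\begin{enumerate}
\item[(L1)] \cite{DiF} Let $A$ be bounded, symmetric, uniformly elliptic and of vanishing mean oscillation on the unit ball $B$, and let $1<r<\infty$. Then $\Div(A\nabla\,\cdot):W^{1,r}_0(B)\to W^{-1,r}(B)$ is an isomorphism. The norm of its inverse is bounded in terms of $n$, $r$, the ellipticity and the VMO modulus. Recall that $W^{1,n}\subset\mathrm{VMO}$.
\item[(L2)] \cite{Sta,Sak} Non-negative $W^{1,2}$ solutions of $\Div(A\nabla\theta)+\beta\cdot\nabla\theta=0$, with $A$ bounded and uniformly elliptic and $\beta\in L^n$, satisfy the Harnack inequality on small balls.
\item[(L3)] \cite{AF,DMS} Let $D\subset\nR^n$ be a bounded Lipschitz domain, $f\in W^{1,n}_0(D)$ and $\mu>0$. There is a Lipschitz function $f'$ vanishing outside $D$ with $|\partial f'|\le C\mu$ and $|\{f'\ne f\}|\le C\mu^{-n}\|\partial f\|_n^n$. The constant does not change when $D$ is dilated.
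\end{enumerate}

\begin{theorem}[Positive mass theorem]\label{pmt}
Let $(N,h)$ be a smooth, connected, scalar-flat manifold of dimension $n\ge3$. Suppose that, outside a compact set, it is isometric to the exterior of a ball in $\nR^n$ with the metric $w^{4/(n-2)}\delta$, where $w=1+A|y|^{2-n}+O(|y|^{1-n})$. Then $A\ge0$.
\end{theorem}

This is due to Schoen and Yau, see \cite{SY79,Sch89} for $n\le7$ and \cite{SY22} for all $n$. Recent proofs are \cite{BHHSZ} for $n\le19$ and \cite[Corollary 1.6]{BW} for all $n$. The latter is stated for positive scalar curvature, to which one reduces by a small superharmonic conformal factor. No orientability is required.

\section{Analytical Results}\label{s3}

\subsection{Regularity of positive solutions}

\begin{proposition}\label{reg}
Let $n\le s<\infty$, let $g\in W^{1,s}_\loc$ be an admissible metric on a connected manifold, and let $c\in L^{s/2}_\loc$. If $u\in W^{1,2}_\loc$ is a non-negative, non-trivial weak solution of $\Lg u=cu$, then $u>0$ almost everywhere and $\log u\in W^{1,s}_\loc$.
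\end{proposition}

\begin{proof}
In a coordinate ball $B$ the equation reads
\begin{equation}\label{weak}
\int A\nabla u\cdot\nabla\zeta-\mathbf V\cdot\nabla(u\zeta)+\mathbf Fu\zeta=0,\qquad\zeta\in W^{1,2}_0(B),
\end{equation}
with $A=a_n\sqrt{\det g}\,g^{-1}$, $\mathbf V\in L^s$ and $\mathbf F\in L^{s/2}$. After shrinking $B$ and rescaling it to unit size, the norms of $\mathbf V$ and $\mathbf F$ are as small as we wish, and the constants in (L1) stay bounded. Since $L^{s/2}\subset W^{-1,s}$, the contraction principle gives $f\in W^{1,s}_0(B)$ with
\begin{equation}\label{riccati}
\Div(A\nabla f)+A\nabla f\cdot\nabla f=\Div\mathbf V+\mathbf F .
\end{equation}
The function $\theta\doteq e^{-f}u$ lies in $W^{1,r}(B)$ for all $r<2$, and $n'<2$. So for $\zeta\in C_c^\infty(B)$ we may test \eqref{weak} with $e^{-f}\zeta$ and \eqref{riccati} with $\theta\zeta$. Combining the two identities gives
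\[
\mathcal P\theta\doteq\Div(A\nabla\theta)+\beta\cdot\nabla\theta=0,\qquad\beta\doteq2A\nabla f\in L^n .
\]
For $n'<r<\infty$ the operator $\beta\cdot\nabla:W^{1,r}_0\to W^{-1,r}$ has norm at most $C_r\|\beta\|_n$. Hence, on small balls, $\mathcal P$ is invertible for any given finite set of such exponents. If $\theta\in W^{1,r}_\loc$ with $n'<r<n$ and $\chi$ is a cut-off function, then
\[
\mathcal P(\chi\theta)=\Div(\theta A\nabla\chi)+(A\nabla\theta+\theta\beta)\cdot\nabla\chi\in W^{-1,\frac{nr}{n-r}},
\]
so that $\theta\in W^{1,nr/(n-r)}_\loc$. After finitely many steps, $\theta$ is continuous and in $W^{1,s}_\loc$. By (L2) it is either positive or identically zero in $B$, and connectedness excludes the second case. Thus $\log u=f+\log\theta\in W^{1,s}_\loc$.
\end{proof}

\subsection{Coordinates at infinity}
Let $g$ be an admissible metric on $M$. We call $p\in M$ \emph{good} if $\sup_r\fint_{B_r(p)}|\partial g|^n<\infty$ in a chart. By the Lebesgue differentiation theorem, almost every point is good. Set $\hat M\doteq M\setminus\{p\}$ and $\tau\doteq\frac1{4n}$.

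\begin{proposition}\label{gauge}
Let $p$ be good. After a change of the smooth structure of $\hat M$ by a $C^1$ diffeomorphism of class $W^{2,n}_\loc$, there are a smooth chart identifying a punctured neighborhood $\Omega$ of $p$ with $\{y\in\nR^n:|y|>R_0\}$, an admissible metric $\hat g$ on $\hat M$ conformal to $g$, and a continuous admissible metric $\gamma=(I+H)^{-1}$ on $\nR^n$, with the following properties.
\begin{enumerate}
\item[$(i)$] $\det\gamma=1$, $\partial_iH^{ij}=0$, $|H|\le C\langle y\rangle^{-\tau}$, $\partial H\in L^n$, and $\int_{B_\ell}|\partial H|^2\le C\ell^{n-2-2\tau}$ for $\ell\ge1$.
\item[$(ii)$] On $\Omega$ the metric $\hat g$ is uniformly elliptic, $\det\hat g=1$ and $\partial\hat g\in L^n$.
\item[$(iii)$] The set $Z\doteq\{y\in\Omega:\hat g\ne\gamma\}$ satisfies $\int_Z\bigl(|y|^{-2}+|\partial\hat g|^2+|\partial\gamma|^2\bigr)\,dy<\infty$.
\end{enumerate}
\end{proposition}

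\begin{proof}
\emph{Step 1: Inversion.} Take coordinates $x$ centered at $p$ and let $\check g=(\det g)^{-1/n}g$. By the Poincar\'e inequality, the averages of $\check g$ over $B_r$ converge at rate $O(r)$ to a positive matrix of determinant one. After a linear change of coordinates, the chart contains $B_2$ and $\fint_{B_r}|\check g-I|^n\le Cr^n$. In the coordinates $z=x/|x|^2$, the unimodular metric conformal to $g$ is
\[
\gamma_0(z)=S(z)\,\check g(x(z))\,S(z),\qquad S(z)=I-2\,\frac{z\otimes z}{|z|^2}.
\]
The matrix $k\doteq\log(\gamma_0^{-1})$ is bounded, symmetric and traceless. On $A_j\doteq\{2^{j-1}<|z|<2^{j+1}\}$ it satisfies
\begin{equation}\label{kdecay}
\int_{A_j}\bigl(|\partial k|^n+2^{-jn}|k|^n\bigr)\,dz\le C2^{-jn}.
\end{equation}

\emph{Step 2: Truncation.} Let $\{\chi_j\}$ be a dyadic partition of unity subordinate to $\{A_j\}$. Apply (L3) with $\mu=2^{-j(1+2\tau)}$ to the components of $\chi_jk$ in a basis of traceless symmetric matrices. We obtain fields $k_j'$ vanishing outside $A_j$, with $|k_j'|+2^j|\partial k_j'|\le C2^{-2\tau j}$. They agree with $\chi_jk$ outside sets $Z_j\subset A_j$ with
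\begin{equation}\label{badset}
|Z_j|\le C2^{2\tau nj}=C2^{j/2}.
\end{equation}
Put $H_0\doteq\exp\bigl(\sum_{j\ge j_0}k_j'\bigr)-I$. Then $\det(I+H_0)=1$ on $\nR^n$, and $I+H_0=\gamma_0^{-1}$ on $\{|z|>2^{j_0}\}\setminus\bigcup Z_j$.

Let $\mathcal X$ be the space of functions on $\nR^n$ with finite norm
\[
\|f\|_{\mathcal X}\doteq\|\langle z\rangle^{\tau-1/2}f\|_{2n}+\|\langle z\rangle^{\tau+1/2}\partial f\|_{2n}.
\]
The inequalities of Morrey and H\"older give
\begin{equation}\label{Xbounds}
|f|\le C\langle z\rangle^{-\tau}\|f\|_{\mathcal X},\qquad
\|\partial f\|_{L^r(A_j)}\le C2^{j(\frac nr-1-\tau)}\|f\|_{\mathcal X}\quad(1\le r\le2n).
\end{equation}
In particular $\mathcal X$ is a Banach algebra. Moreover $\|H_0\|_{\mathcal X}\le C2^{-\tau j_0}$.

\emph{Step 3: The gauge.} We look for $\Phi(z)=z+\xi(z)$, with $W\doteq D\xi$ small in $\mathcal X$, such that
\begin{equation}\label{dirac}
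\partial_i\Bigl(J^{1-\frac2n}(I+H_0)^{ij}\partial_j\Phi^m\Bigr)=0,\qquad J\doteq\det D\Phi .
\end{equation}
This has the form
\[
\Delta\xi+\bigl(1-\tfrac2n\bigr)\nabla\Div\xi=-\Div\bigl(H_0+\mathcal N(H_0,W)\bigr),
\]
where $\mathcal N$ is analytic and vanishes to second order at the origin. The operator on the left is elliptic. So it suffices to solve $W=\mathcal K(H_0+\mathcal N(H_0,W))$, where $\mathcal K$ is a Fourier multiplier which is homogeneous of degree zero, is smooth away from the origin, and takes values in gradients.

Such multipliers are bounded on $L^{2n}$ with a Muckenhoupt $A_{2n}$ weight \cite[Chapter V]{Ste}. The weights $\langle z\rangle^{\frac12\pm n}$ are of this type, because $-n<\frac12\pm n<n(2n-1)$. As $\mathcal K$ commutes with derivatives, it is bounded on $\mathcal X$. For large $j_0$ the contraction principle gives a solution with $\|W\|_{\mathcal X}\le C2^{-\tau j_0}$.

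Normalize $\Phi(0)=0$. Since $D\Phi$ is continuous and uniformly close to $I$, the map $\Phi$ is a bi-Lipschitz $C^1$ diffeomorphism of $\nR^n$. So is $z+\chi\xi$, where $\chi$ is a cut-off function equal to $0$ on $B_2$ and to $1$ outside $B_3$. The latter map extends by the identity to a diffeomorphism of $\hat M$, and we use it to change the smooth structure. Then $y=\Phi(z)$ is a smooth chart near infinity. Define
\[
\gamma^{-1}\circ\Phi\doteq J^{-\frac2n}D\Phi\,(I+H_0)\,D\Phi^T,\qquad
\hat g^{-1}\circ\Phi\doteq J^{-\frac2n}D\Phi\,\gamma_0^{-1}D\Phi^T,
\]
the second for large $|z|$. Both metrics are unimodular. We extend $\hat g$ to $\hat M$ by cutting off the logarithm of its conformal factor with respect to $g$.

For a test function $\zeta$, a change of variables and \eqref{dirac} give
\[
\int\gamma^{lm}\partial_l\zeta\,dy=\int J^{1-\frac2n}(I+H_0)^{ij}\partial_j\Phi^m\,\partial_i(\zeta\circ\Phi)\,dz=0 .
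\]
The remaining claims in $(i)$ and $(ii)$ follow from \eqref{kdecay} and \eqref{Xbounds}. Finally, $Z\subset\Phi(\bigcup Z_j)$ if $R_0$ is large. By H\"older's inequality,
\[
\int_{Z_j}\bigl(|z|^{-2}+|\partial k|^2+|\partial H_0|^2+|\partial W|^2\bigr)
\le C\bigl(2^{-2j}|Z_j|+2^{-2j}|Z_j|^{1-\frac2n}+2^{-j}|Z_j|^{1-\frac1n}\bigr).
\]
By \eqref{badset} this is at most $C2^{-j/2}$, which proves $(iii)$.
\end{proof}

\subsection{The second variation at a bubble}
Let $\mathcal H$ be the Hilbert space of symmetric matrix fields on $\nR^n$ with $\int U^2(|\partial H|^2+|y|^{-2}|H|^2)<\infty$. Smooth compactly supported fields are dense in it. On $\mathcal H\times\dW(\nR^n)$ consider the continuous quadratic form
\begin{align*}
\mathcal Q(H,\varphi)\doteq\int_{\nR^n}\Bigl(&U^2F_2(H)+(n-2)\langle y\rangle^{2-2n}|H|^2+2a_nH(dU,d\varphi)+2\,\partial_jH^{jk}\partial_k(U\varphi)\\
&+a_n|d\varphi|^2-(2^*-1)\kappa U^{2^*-2}\varphi^2\Bigr)\,dy .
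\end{align*}

\begin{lemma}\label{second}
For each traceless $H\in\mathcal H$ there is $\varphi\in\dW$ with $\int U^{2^*-1}\varphi=0$ and $\mathcal Q(H,\varphi)\le0$. The inequality is strict unless
\begin{equation}\label{puregauge}
H^{ij}=\partial_iX_j+\partial_jX_i-\tfrac2n(\Div X)\,\delta_{ij}\qquad\text{for some }X\in W^{2,2}_\loc(\nR^n).
\end{equation}
\end{lemma}

\begin{proof}
The round metric $g_0=U^{4/(n-2)}\delta$ is a critical point of $\mathcal S(h)\doteq\int_{\nS^n}(\R_h-\frac{2\kappa}{2^*})\,d\mu_h$. The Hessian $\mathcal S''$ at $g_0$ is continuous on $W^{1,2}$ tensors. By diffeomorphism invariance, its kernel contains all Lie derivatives $\mathcal L_Yg_0$ with $Y\in W^{2,2}$. On traceless divergence-free tensors it is given by \cite[4.60]{Bes}
\begin{equation}\label{TT}
\mathcal S''(k,k)=-\frac12\int_{\nS^n}\bigl(|\nabla k|^2+8|k|^2\bigr)\,d\mu_{g_0}.
\end{equation}

Suppose first that $H$ and $\varphi$ are smooth with compact support, and let $g_t=(U+t\varphi)^{4/(n-2)}e^{-tH}$. Then
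\[
\mathcal S(g_t)=E_{e^{-tH}}(U+t\varphi)-\frac{2\kappa}{2^*}\int(U+t\varphi)^{2^*}dy .
\]
By \eqref{unimod} and \eqref{bubble}, the coefficient of $t^2$ on the right is $\mathcal Q(H,\varphi)$. Hence
\begin{equation}\label{QS}
\mathcal Q(H,\varphi)=\tfrac12\mathcal S''(\dot g,\dot g),\qquad\dot g\doteq\tfrac4{n-2}\,\frac\varphi U\,g_0-U^{\frac4{n-2}}H .
\end{equation}
The map $H\mapsto U^{4/(n-2)}H$ is bounded from $\mathcal H$ to $W^{1,2}(\nS^n)$, and $\varphi\mapsto\varphi/U$ is an isomorphism from $\dW(\nR^n)$ to $W^{1,2}(\nS^n)$. So \eqref{QS} holds for all traceless $H\in\mathcal H$ and all $\varphi\in\dW$.

Solving the elliptic system for the conformal Killing operator of $g_0$, we decompose
\[
-U^{\frac4{n-2}}H=k+\mathcal L_Yg_0-\tfrac2n(\Div_{g_0}Y)\,g_0,
\]
with $Y\in W^{2,2}(\nS^n)$ and $k$ traceless and divergence-free. Choose $\varphi=\frac{n-2}{2n}U\Div_{g_0}Y$. Then $\int U^{2^*-1}\varphi=0$ and $\dot g=k+\mathcal L_Yg_0$, so $\mathcal Q(H,\varphi)=\frac12\mathcal S''(k,k)$. By \eqref{TT} this is negative unless $k=0$. In that case the conformal covariance of the conformal Killing operator gives \eqref{puregauge} with $X=-Y$.
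\end{proof}

\section{The decompactified manifold}\label{s4}

In this section $g$ is an admissible metric on $M$ with $\lambda(M,g)\ge\Lambda$, the point $p$ is good, and $\hat g$, $\gamma$, $H$, $Z$ are as in Proposition~\ref{gauge}. We fix a smooth background metric $b$ on $\hat M$ and a smooth positive function $\varrho$, equal to $\delta$ and to $|y|$ on $\Omega$, enlarging $R_0$ if necessary. Then $V\in L^n$ and $F\in L^{n/2}$ on all of $\hat M$. By \eqref{conf} and density,
\begin{equation}\label{sob}
E_{\hat g}(v)\ge\Lambda\|v\|_{2^*}^2\qquad\text{for all }v\in\dW(\hat M).
\end{equation}

\subsection{Decay at infinity}

\begin{proposition}\label{finite}
We have $\int_\Omega\bigl(|\partial\hat g|^2+|y|^{-2}|\hat g-\delta|^2\bigr)\,dy<\infty$.
\end{proposition}

\begin{proof}
By Proposition~\ref{gauge}$(iii)$ it suffices to show that
\[
N(\ell)\doteq\int_{B_\ell}\bigl(|\partial H|^2+|y|^{-2}|H|^2\bigr)\,dy
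\]
is bounded. Suppose instead that $N(\ell)\to\infty$.

\emph{Step 1: A Sobolev inequality for $\gamma$.} Let $u\in\dW(\nR^n)$ satisfy $|u|+\langle y\rangle|du|\le K$. Let $\chi$ be a fixed cut-off function supported in $\Omega$ and equal to one near infinity. The integrands of $E_{\hat g}(\chi u)$ and $E_\gamma(\chi u)$ agree almost everywhere outside $Z$. On $Z$ both are bounded by $CK^2(|y|^{-2}+|\partial\hat g|^2+|\partial\gamma|^2)$. Replacing $\chi u$ by $u$ changes $E_\gamma$ and $\|\cdot\|_{2^*}^2$ by at most $CK^2$. Hence \eqref{sob} gives
\begin{equation}\label{defect}
E_\gamma(u)\ge\Lambda\|u\|_{2^*}^2-CK^2 .
\end{equation}

\emph{Step 2: Choice of scales.} Since $N(\ell)\le C\ell^{n-2-2\tau}$, the function $N(\ell)/\ell^{n-2-\tau}$ attains its maximum over $[j,\infty)$ at some $\ell_j$. Set
\[
t_j^2\doteq\ell_j^{2-n}N(\ell_j)\to0,\qquad H_j(y)\doteq t_j^{-1}H(\ell_jy).
\]
Then
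\begin{equation}\label{growth}
\int_{B_s}\bigl(|\partial H_j|^2+|y|^{-2}|H_j|^2\bigr)\le s^{n-2-\tau}\quad\text{for }s\ge1,\qquad\text{with equality at }s=1 .
\end{equation}
In particular $H_j$ is bounded in $\mathcal H$. Along a subsequence, $H_j\to H_\infty$ weakly in $\mathcal H$ and strongly in $L^2_\loc$, and the limit
\[
D\doteq\lim_j\int U^2|\partial(H_j-H_\infty)|^2
\]
exists. The field $H_\infty$ is divergence-free. It is traceless because $|\tr H_j|\le Ct_j|H_j|^2$.

Cubic terms are negligible:
\begin{equation}\label{cubic}
\int|t_jH_j|\,U^2\bigl(|\partial H_j|^2+|y|^{-2}|H_j|^2\bigr)\to0 .
\end{equation}
Indeed, for any $R\ge1$ the region $|y|\ge R/\ell_j$ contributes at most $CR^{-\tau}$, and its complement at most $CN(R)/N(\ell_j)$.

\emph{Step 3: Expansion.} Fix $\varphi\in C_c^\infty(\nR^n)$ with $\int U^{2^*-1}\varphi=0$. Let $u_j=U+t_j\varphi$ and $\gamma_j=(I+t_jH_j)^{-1}$. We apply \eqref{defect} to $u_j(\cdot/\ell_j)$, with $K$ independent of $j$. Since $\ell_j^{2-n}=t_j^2/N(\ell_j)$, we get
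\begin{equation}\label{rescaled}
E_{\gamma_j}(u_j)\ge\Lambda\|u_j\|_{2^*}^2-o(t_j^2).
\end{equation}
The vector field $V$ of $\gamma_j$ vanishes. By \eqref{unimod} and \eqref{cubic},
\begin{align*}
E_{\gamma_j}(u_j)&=\kappa\omega+a_nt_j\int H_j(dU,dU)\\
&\quad+t_j^2\int\bigl(a_n|d\varphi|^2+2a_nH_j(dU,d\varphi)+U^2F_2(H_j)\bigr)+o(t_j^2),\\
\Lambda\|u_j\|_{2^*}^2&=\kappa\omega+(2^*-1)\kappa\,t_j^2\int U^{2^*-2}\varphi^2+o(t_j^2).
\end{align*}
As $H_j$ is divergence-free, $\int H_j^{ik}\partial_i\partial_k(U^2)=0$. So \eqref{bubble}, \eqref{unimod} and \eqref{cubic} give
\[
a_n\int H_j(dU,dU)=2(n-2)\int\langle y\rangle^{2-2n}\tr H_j=(n-2)\,t_j\int\langle y\rangle^{2-2n}|H_j|^2+o(t_j).
\]
Thus \eqref{rescaled} says that $\liminf_j\mathcal Q(H_j,\varphi)\ge0$.

\emph{Step 4: The limit.} For divergence-free $T\in\mathcal H$, two integrations by parts give
\[
\int U^2\partial_lT^{ik}\partial_kT^{il}=\int T^{ik}T^{il}\partial_k\partial_l(U^2).
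\]
Hence the only term of $\mathcal Q(H_j,\varphi)$ that involves derivatives of $H_j$ is $-\frac14\int U^2|\partial H_j|^2$. The other terms converge, by the strong convergence in $L^2_\loc$ and the uniform control of the tails in \eqref{growth}. Therefore
\[
\mathcal Q(H_\infty,\varphi)\ge\tfrac14D .
\]
By density this holds for every $\varphi\in\dW$ with $\int U^{2^*-1}\varphi=0$. Lemma~\ref{second} now shows that $D=0$ and that $H_\infty$ has the form \eqref{puregauge}.

Taking the divergence gives $\Delta X+(1-\frac2n)\nabla\Div X=0$. Hence $X$ is biharmonic, and so is $H_\infty$. By \eqref{growth}, $\fint_{B_s}|H_\infty|^2\le Cs^{-\tau}$ for $s\ge1$, so interior estimates force $H_\infty=0$. Together with $D=0$, this gives $H_j\to0$ in $W^{1,2}(B_1)$. By Hardy's inequality, this contradicts the equality in \eqref{growth}.
\end{proof}

\subsection{The mass}
Let $\mathscr A$ be the set of admissible metrics $h$ on $\hat M$ that are uniformly equivalent to $b$ and satisfy $\nabla^bh\in L^2\cap L^n$ and $(h-b)/\varrho\in L^2$. We have just shown that $\hat g\in\mathscr A$. For $h\in\mathscr A$ we have $V\in L^2\cap L^n$ and $F\in L^1\cap L^{n/2}$. So the integral \eqref{energy} converges for $u\in1+\dW$ and depends continuously on $u$. Define
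\[
\mathbf m(h)\doteq-\inf_{v\in\dW}E_h(1+v).
\]
We call $h$ \emph{coercive} if $E_h(v)\ge c\|dv\|_2^2$ on $\dW$ for some $c>0$. In that case the infimum is attained at some $w=1+v$, which solves $\mathscr L_hw=0$. Passing to $|w|$, we may assume $w\ge0$. The metric $\hat g$ is coercive, by \eqref{sob} and the bound $E_{\hat g}(v)\ge c\|dv\|_2^2-C\|v\|_{2^*}^2$.

\begin{lemma}\label{upper}
We have $\mathbf m(\hat g)\le0$.
\end{lemma}

\begin{proof}
Let $w=1+v$ with $v\in C_c^\infty(\hat M)$, and choose $R>R_0$ such that $v=0$ on $\Omega_R\doteq\{|y|>R\}$. We test \eqref{sob} with $wU_\ell$, where $U_\ell\doteq(1+\varrho^2/\ell^2)^{1-n/2}$, and let $\ell\to\infty$. Since $\det\hat g=1$ on $\Omega$,
\[
\Lambda\|wU_\ell\|_{2^*}^2=\Lambda\bigl(\omega\ell^n+O(1)\bigr)^{\frac{n-2}n}=\kappa\omega\ell^{n-2}+o(1).
\]
On the compact set $\hat M\setminus\Omega_R$ we have $wU_\ell\to w$ in $C^1$. On $\Omega_R$ write $\hat g^{-1}=I+\hat H$. There the integrand of $E_{\hat g}(wU_\ell)$ is
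\[
a_n|dU_\ell|^2+FU_\ell^2+\Bigl(a_n\hat H(dU_\ell,dU_\ell)+\partial_j\hat H^{jk}\partial_k(U_\ell^2)\Bigr).
\]
The first two terms integrate to $\kappa\omega\ell^{n-2}+\int_{\Omega_R}F+o(1)$. We integrate the last one by parts. The boundary term is $O(\ell^{-2})$ on $\partial\Omega_R$ and vanishes at infinity. By \eqref{bubble}, what remains is
\[
2(n-2)\int_{\Omega_R}\ell^{-2}\langle y/\ell\rangle^{2-2n}\tr\hat H\,dy .
\]
This integrand tends to zero pointwise and is bounded by $C|y|^{-2}|\hat H|^2\in L^1$. We conclude that
\[
0\le E_{\hat g}(wU_\ell)-\Lambda\|wU_\ell\|_{2^*}^2\longrightarrow E_{\hat g}(w),
\]
and the lemma follows by density.
\end{proof}

\begin{lemma}\label{lower}
If $h\in\mathscr A$ is coercive, then $\mathbf m(h)\ge0$.
\end{lemma}

\begin{proof}
Note that $(h-b)/\varrho\in L^2\cap L^\infty\subset L^n$. By cutting off $h-b$ and mollifying, we find smooth metrics $h_j$, Euclidean near infinity and uniformly equivalent to $b$, such that $h_j\to h$ almost everywhere and $\nabla^bh_j\to\nabla^bh$ in $L^2\cap L^n$. Then $V_j\to V$ in $L^2\cap L^n$ and $F_j\to F$ in $L^1\cap L^{n/2}$. Consequently, if $v_j\rightharpoonup v$ in $\dW$ and $\epsilon\in\{0,1\}$, the last two terms of $E_{h_j}(\epsilon+v_j)$ in \eqref{energy} converge to those of $E_h(\epsilon+v)$. The first term is lower semicontinuous.

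The $h_j$ are uniformly coercive for large $j$. Otherwise, along a subsequence, there are $v_j\rightharpoonup v$ with $\|dv_j\|_2=1$ and $\limsup E_{h_j}(v_j)\le0$. Then $E_h(v)\le0$, so $v=0$. The lower order terms therefore tend to zero, and $\liminf E_{h_j}(v_j)>0$, a contradiction.

Let $w_j=1+v_j\ge0$ be the minimizer for $h_j$. It is smooth, and positive by the strong maximum principle. Near infinity it is harmonic, so $w_j=1+A_j|y|^{2-n}+O(|y|^{1-n})$. Theorem~\ref{pmt} applies to $w_j^{4/(n-2)}h_j$, and integration by parts gives
\[
E_{h_j}(w_j)=-a_n(n-2)|\nS^{n-1}|A_j\le0 .
\]
By uniform coercivity, $v_j$ is bounded in $\dW$. Any weak limit point $v$ satisfies $E_h(1+v)\le0$.
\end{proof}

\subsection{A conformal Ricci-flat metric}

\begin{theorem}\label{ricciflat}
Suppose that $\lambda(M,g)\ge\Lambda$. For each good point $p$ there is $\phi_p\in W^{1,n}_\loc(M\setminus\{p\})$ such that $P_g[\phi_p]=0$ on $M\setminus\{p\}$, and such that every punctured neighborhood of $p$ has infinite volume for $e^{-2\phi_p}g$.
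\end{theorem}

\begin{proof}
Let $w\ge0$ be the minimizer for $\hat g$. Lemmas~\ref{upper} and~\ref{lower} give $E_{\hat g}(w)=0$, and Proposition~\ref{reg} gives $\log w\in W^{1,n}_\loc$. Define $\phi=\phi_p$ by $e^{-2\phi}g=w^{4/(n-2)}\hat g$. Since $w-1\in L^{2^*}$, the end has infinite volume for this metric.

Let $k\in L^\infty\cap W^{1,n}$ be a compactly supported symmetric 2-tensor. Write $\hat g=\psi^{4/(n-2)}g$, and let $h_t=\psi^{4/(n-2)}(g+tk)$. The bilinear forms of $h_t$ and $\hat g$ differ by $O(t)$, and only on the support of $k$. So $h_t$ is coercive for small $t$. As $E_{\hat g}(w,v)=0$ for all $v\in\dW$,
\[
E_{h_t}(w+v)\ge E_{h_t}(w)-C|t|\,\|dv\|_2+c\|dv\|_2^2\ge E_{h_t}(w)-Ct^2 .
\]
Lemma~\ref{lower} yields $E_{h_t}(w)\le Ct^2$. The function $t\mapsto E_{h_t}(w)$ is smooth and vanishes at $t=0$, so its derivative there is zero.

Put $G\doteq\psi w=e^{-(n-2)\phi/2}$, and let $\zeta$ be a cut-off function equal to one near the support of $k$. By \eqref{conf} we have shown that $\frac d{dt}\big|_{t=0}E_{g+tk}(\zeta G)=0$. This statement holds equally in the original smooth structure, to which we now return. For smooth data, the first variation of the total scalar curvature reads
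\[
\frac d{dt}\Big|_{t=0}E_{g+tk}(\zeta G)=-(n-2)\int\langle T,G^2k\rangle_g\,d\mu_g,\qquad T\doteq P_g[\phi]-(\tr_gP_g[\phi])\,g .
\]
This identity extends to our data, with the integral read as the pairing of $W^{-1,n}$ and $W^{1,n'}$. Indeed, when $g$, $k$ and $\phi$ are mollified, $G$ converges in $W^{1,2}_\loc$, $G^2k$ in $W^{1,n'}$, and $T$ in the weak sense of $W^{-1,n}_\loc$.

Finally take $k=\min\{G^{-2},j\}\,k_0$ with $k_0\in C_c^\infty$. Then $G^2k=\min\{1,jG^2\}\,k_0\to k_0$ in $W^{1,n}$ as $j\to\infty$. Hence $T=0$. Taking the trace gives $P_g[\phi]=0$.
\end{proof}

\section{The Yamabe Problem}\label{s5}

\subsection{The Aubin--Trudinger--Yamabe theorem}
For $W^{1,s}$ metrics with $s>n$ the next result is due to Zhang \cite{Zha}. Since admissible metrics may be discontinuous, we use a concentration argument in the manner of P.-L.~Lions \cite{Lio}.

\begin{theorem}\label{aubin}
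If $g$ is admissible and $\lambda(M,g)<\Lambda$, then $\lambda(M,g)$ is attained by a non-negative function.
\end{theorem}

\begin{proof}
Write $\lambda=\lambda(M,g)$. Let $u_j\ge0$ be a minimizing sequence with $\|u_j\|_{2^*}=1$. It is bounded in $W^{1,2}$, so we may assume that it converges to some $u$ weakly and almost everywhere.

Suppose that $u\ne0$. If $\lambda\le0$, then $E_g(u)\le\lambda\le\lambda\|u\|_{2^*}^2$. If $\lambda>0$, the Brezis--Lieb lemma \cite{BL} gives
\[
\lambda=E_g(u)+\lim E_g(u_j-u)\ge E_g(u)+\lambda\bigl(1-\|u\|_{2^*}^{2^*}\bigr)^{2/2^*}\ge E_g(u)+\lambda\bigl(1-\|u\|_{2^*}^2\bigr).
\]
In either case $u$ is a minimizer.

Suppose now that $u=0$. Then $\lambda=\lim a_n\|du_j\|_2^2>0$. For $\zeta\in W^{1,2}$ and $t\in\nR$, the convexity of $\|\cdot\|_{2^*}^2$ gives
\[
0\le E_g(u_j+t\zeta)-\lambda\|u_j+t\zeta\|_{2^*}^2\le E_g(u_j)-\lambda+2t\bigl\langle\Lg u_j-\lambda u_j^{2^*-1},\zeta\bigr\rangle+t^2E_g(\zeta).
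\]
So $\Lg u_j-\lambda u_j^{2^*-1}\to0$ in $W^{-1,2}$. The lower order part of $\Lg$ is compact, and therefore
\begin{equation}\label{PS}
-a_n\Delta_gu_j-\lambda u_j^{2^*-1}\to0\quad\text{in }W^{-1,2}(M).
\end{equation}

For $f\in W^{1,2}(\nR^n)$ put $\sigma(f)\doteq\sup_{x,r}r^{(n-2)/2}\fint_{B_r(x)}|f|$, and let $\mathcal M$ be the maximal operator. For almost every $x$ and all $r$,
\[
|f(x)|\le Cr\,\mathcal M|df|(x)+r^{(2-n)/2}\sigma(f).
\]
Optimizing in $r$ and integrating gives $\int|f|^{2^*}\le C\sigma(f)^{4/(n-2)}\int|df|^2$. We apply this to the pieces of $u_j$ in a partition of unity. Along a subsequence we find, in a fixed chart, balls with $r_j^{(n-2)/2}\fint_{B_{r_j}(x_j)}u_j\ge c>0$. Moreover $r_j\to0$, because $u_j\to0$ in $L^1$.

Along a further subsequence, $r_j^{(n-2)/2}u_j(x_j+r_j\,\cdot)$ converges weakly in $W^{1,2}_\loc$ to some non-zero $v\in\dW(\nR^n)$. The derivatives of $g(x_j+r_j\,\cdot)$ tend to zero in $L^n_\loc$. So we may assume that these metrics converge almost everywhere to a constant metric $g_\infty$. With respect to $g_\infty$ we have $\|v\|_{2^*}\le1$ and, by \eqref{PS}, $-a_n\Delta v=\lambda v^{2^*-1}$. The Euclidean Sobolev inequality gives $\Lambda\|v\|_{2^*}^2\le\lambda\|v\|_{2^*}^{2^*}\le\lambda\|v\|_{2^*}^2$, a contradiction.
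\end{proof}

\subsection{The case of equality}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Assume that $\lambda(M,g)\ge\Lambda$, so that Theorem~\ref{ricciflat} provides $\phi_q$ for every good point $q$. Fix a good point $p$ and let $\bar g\doteq e^{-2\phi_p}g$ on $\hat M=M\setminus\{p\}$. Its Levi-Civita connection $\bar\nabla$ has Christoffel symbols in $L^n_\loc$. Norms and inner products without a subscript refer to $\bar g$.

\emph{Step 1: Distance functions.} Let $q\ne p$ be good, and set $\psi\doteq\phi_q-\phi_p$ on $M\setminus\{p,q\}$. Subtracting the equations $P_g[\phi_q]=0$ and $P_g[\phi_p]=0$ gives
\[
\bar\nabla^2\psi+d\psi\otimes d\psi=\tfrac12|d\psi|^2\bar g .
\]
In particular $\psi\in W^{2,n/2}_\loc$. For $\rho_q\doteq e^{\psi/2}$ this becomes
\begin{equation}\label{hess}
\rho_q\bar\nabla^2\rho_q=|d\rho_q|^2\bar g-d\rho_q\otimes d\rho_q .
\end{equation}
The function $|d\rho_q|=\frac12e^{(\phi_p+\phi_q)/2}|d\psi|_g$ is in $W^{1,r}_\loc$ for $1\le r<\frac n2$. By \eqref{hess}, $\bar\nabla^2\rho_q(\bar\nabla\rho_q,\cdot)=0$ almost everywhere, so $|d\rho_q|$ is constant. The constant is not zero, since near $q$ the metric $e^{-2\phi_q}g=\rho_q^{-4}\bar g$ has infinite volume and $\bar g$ has finite volume. Adding a constant to $\phi_q$, we arrange that $|d\rho_q|=1$. Then
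\[
|d\rho_q|_g=e^{-\phi_p},\qquad|d(\rho_q^{-1})|_g=e^{-\phi_q}.
\]
Points are removable for Sobolev functions. Hence $\rho_q\in W^{1,r}_\loc(M\setminus\{p\})$ and $\rho_q^{-1}\in W^{1,r}_\loc(M\setminus\{q\})$ for all $r<\infty$, and both are continuous there. In particular $\rho_q>0$ away from $q$. The infinite volumes at $q$ and at $p$ force $\rho_q(q)=0$ and $\rho_q\to\infty$ at $p$.

For $s_q\doteq\rho_q^2$, equation \eqref{hess} gives
\begin{equation}\label{sq}
\bar\nabla^2s_q=2\bar g,\qquad|ds_q|^2=4s_q .
\end{equation}
Removing the point $q$ once more, we see that $s_q\in W^{2,r}_\loc(\hat M)$ for all $r<n$, and that \eqref{sq} holds almost everywhere on $\hat M$.

\emph{Step 2: Euclidean coordinates.} Fix a good point $o\ne p$. Let $\mathcal V$ be the space of functions $f$ that lie in $W^{2,r}_\loc(\hat M)$ for all $r<n$ and satisfy $\bar\nabla^2f=0$ and $f(o)=0$. For $f,f'\in\mathcal V$ the function $\langle df,df'\rangle$ has zero weak gradient. It is therefore constant and defines an inner product on $\mathcal V$. Thus $m\doteq\dim\mathcal V\le n$. Let $y=(y^1,\dots,y^m)$ be an orthonormal basis.

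By \eqref{sq}, $\langle ds_o,dy^i\rangle-2y^i$ is constant. The constant is zero, because $|ds_o|=2\rho_o\to0$ at $o$. Bessel's inequality then gives $s_o\ge|y|^2$.

For good $q\ne p$, \eqref{sq} shows that $s_q=s_o-2\beta\cdot y+c$ for some $\beta\in\nR^m$ and $c\in\nR$. Inserting this into $|ds_q|^2=4s_q$ gives $c=|\beta|^2$. Therefore
\[
s_q=(s_o-|y|^2)+|y-\beta|^2 .
\]
Both summands are non-negative, so both vanish at $q$. Good points are dense, and we conclude that
\begin{equation}\label{dist}
s_o=|y|^2,\qquad\rho_q=|y-y(q)|\quad\text{for all good }q\ne p .
\end{equation}
Taking the Hessian of the first identity gives $\bar g=\sum_idy^i\otimes dy^i$. In particular $m=n$.

\emph{Step 3: The conformal map.} In a chart, $e^{n\phi_p}(\det g)^{-1/2}\det Dy$ takes the values $\pm1$ and lies in $W^{1,1}_\loc$, so it is locally constant. Hence, up to orientation, $y$ is locally a non-constant quasiregular map. That is, it is continuous, of class $W^{1,n}_\loc$, and satisfies $|Dy|^n\le C\det Dy$. Such maps are open, by Reshetnyak's theorem \cite[Chapter I]{Ric}.

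Suppose that two distinct points have the same image under $y$, and let $O_1,O_2$ be disjoint neighborhoods of them. The non-empty open set $O_1\cap y^{-1}(y(O_2))$ contains a good point $q$. By \eqref{dist}, $\rho_q$ vanishes somewhere in $O_2$, which is impossible. So $y$ is injective.

Since $|y|=\rho_o\to\infty$ at $p$, composing $y$ with inverse stereographic projection gives a continuous injection $\Psi:M\to\nS^n$. It is a homeomorphism by invariance of domain. Moreover $\Psi^*g_{\nS^n}=4(1+s_o)^{-2}\bar g=e^{-2\phi}g$, where
\[
\phi\doteq\phi_p+\log\frac{1+\rho_o^2}2=\phi_o+\log\frac{1+\rho_o^{-2}}2 .
\]
The first expression is in $W^{1,n}_\loc$ away from $p$, and the second away from $o$. So $\phi\in W^{1,n}(M)$, and $\Psi\in W^{1,r}$ for all $r<\infty$.

\emph{Step 4: The minimizer.} Let $\eta\doteq\phi-\phi_p=\log\frac{1+s_o}2$. By \eqref{sq}, on $\hat M$ we have
\[
P_g[\phi]=P_g[\phi]-P_g[\phi_p]=\bar\nabla^2\eta+d\eta\otimes d\eta-\tfrac12|d\eta|^2\bar g=\frac{2\,\bar g}{(1+s_o)^2}=\tfrac12e^{-2\phi}g .
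\]
Put $u\doteq e^{-(n-2)\phi/2}\in W^{1,2}(M)$. Testing the last identity with $u\zeta g$ for $\zeta\in C_c^\infty(\hat M)$ shows that $\Lg u=n(n-1)u^{2^*-1}$ on $\hat M$. The equation holds on all of $M$, because a point has zero capacity. The area formula gives $\int u^{2^*}d\mu_g=|\nS^n|$. Hence
\[
\frac{E_g(u)}{\|u\|_{2^*}^2}=n(n-1)|\nS^n|^{2/n}=\Lambda .
\]
Thus $\lambda(M,g)=\Lambda$, and $u$ attains it.
\end{proof}

\subsection{Existence and regularity of Yamabe metrics}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By Theorem~\ref{aubin} and Theorem~\ref{thmB}, there is a minimizer $u\ge0$ with $\|u\|_{2^*}=1$. It solves \eqref{yamabe} with $\lambda=\lambda(M,g)$. Proposition~\ref{reg} with $s=n$ and $c=\lambda u^{2^*-2}\in L^{n/2}$ gives $\log u\in W^{1,n}(M)$. Then $c\in L^r$ for all $r<\infty$, and a second application of the proposition proves $(i)$.

Under the hypothesis of $(ii)$ we have $g\in W^{1,s}$ for some $s>n$, so $u$ is continuous and strictly positive. We use linear regularity in the form of \cite[Theorem 3.6]{ACR1}: if $g\in W^{j,q}$ with $j\ge2$ and $q>\frac n2$, and if $u\in L^{q'}$ satisfies $\Lg u\in W^{j-2,q}$, then $u\in W^{j,q}$. With $j=2$ this gives $u\in W^{2,q}$. For $j\ge2$, positive functions in $W^{j,q}$ have their powers and their logarithm in $W^{j,q}$. Induction on $j$ gives $\log u\in W^{k,q}$. The last assertion of the theorem follows from \eqref{conf}.
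\end{proof}

\section{Optimality of the exponent}\label{s6}

We combine two familiar devices. Small rapid oscillations of a metric lower its scalar curvature (compare \cite{Loh}), and logarithmic cut-off functions decouple the summands of a connected sum (compare \cite{Kob}).

\begin{proof}[Proof of Theorem~\ref{thmC}]
Fix $0\ne\chi\in C_c^\infty(B_1)$ and the matrix $S=\operatorname{diag}(0,1,-1,0,\dots,0)$. On $\nR^n$ consider the unimodular metrics
\[
\gamma_{K,m}\doteq\exp\Bigl(-\frac Km\,\chi(x)\sin(mx^1)\,S\Bigr).
\]
For fixed $K$, \eqref{unimod} gives $V=O(1/m)$ and $F=-\frac12K^2\chi^2\cos^2(mx^1)+O(1/m)$. Hence
\[
E_{\gamma_{K,m}}(\chi)\to a_n\int|d\chi|^2-\frac{K^2}4\int\chi^4\qquad\text{as }m\to\infty .
\]
Fix $K_0$ and $m_0$ such that $E_{\gamma_{K_0,m}}(\chi)\le-\|\chi\|_{2^*}^2$ for all $m\ge m_0$.

In a flat coordinate ball around $p$, choose balls $D_j$, $j\ge1$, with disjoint closures that avoid $p$ and converge to it. Choose concentric smaller balls $B_j=B_{r_j}(x_j)$ with $r_{j+1}\le r_j/2$. Given $K_j\in[0,K_0]$, put $\gamma_j\doteq\gamma_{K_j,m_0+j}$, and replace the flat metric on $B_j$ by $\gamma_j((x-x_j)/r_j)$. The resulting metric $g$ satisfies
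\[
|g-\delta|\le C/j,\qquad|\partial g|\le C/r_j,\qquad|\partial^2g|\le Cj/r_j^2\qquad\text{on }B_j .
\]
So it has the regularity claimed. The form $E_g$ is still bounded on $W^{1,2}$, by H\"older's inequality in Lorentz spaces and the embedding $W^{1,2}\subset L^{2^*,2}$.

$(i)$ Start from any smooth metric on $M$ that is flat near $p$, and take $K_j=K_0$. Suppose that $u$ is a solution as in the statement. For $\zeta_j\doteq\chi((x-x_j)/r_j)$ we have
\[
-\|\zeta_j\|_{2^*}^2\ge E_g(\zeta_j)=\int\Bigl(a_nu^2|d(\zeta_j/u)|^2+\lambda u^{2^*-2}\zeta_j^2\Bigr)d\mu_g\ge-|\lambda|\,\|u\|_{L^{2^*}(B_j)}^{2^*-2}\|\zeta_j\|_{2^*}^2 .
\]
This is impossible for large $j$, since $u\in L^{2^*}(M)$.

$(ii)$ We start from $(\nR^n,\delta)$ and compactify with the factor $U^{4/(n-2)}$. The Yamabe invariant is then the infimum of the quotient over $\dW(\nR^n)$. For $m\ge m_0$, the invariant of $\gamma_{K,m}$ is continuous in $K$, equal to $\Lambda$ at $K=0$, and negative at $K=K_0$. Fix $0<\varepsilon<\Lambda-\mu$, let $\varepsilon_j\doteq2^{-j}\varepsilon$, and choose $K_j$ such that $\gamma_j$ has invariant $\mu+2\varepsilon_j$. Then take $r_j$ so small that the following two conditions hold.
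\begin{itemize}
\item Some function supported in $D_j$ has quotient at most $\mu+3\varepsilon_j$. This is achieved by rescaling a compactly supported test function for $\gamma_j$.
\item There is a Lipschitz function $\vartheta_j$, equal to $\frac\pi2$ on $B_j$ and to $0$ outside $D_j$, with $a_n\|d\vartheta_j\|_n^2\le\varepsilon_j$. This is achieved by a logarithmic cut-off.
\end{itemize}
The first condition gives $\lambda(\nS^n,g)\le\mu$.

Let $\eta_j=\sin\vartheta_j$ for $j\ge1$ and $\eta_0=\cos(\sum_j\vartheta_j)$, so that $\sum_{j\ge0}\eta_j^2=1$. For $0\ne u\in\dW$,
\[
E_g(u)=\sum_{j\ge0}E_g(\eta_ju)-a_n\sum_{j\ge1}\int|d\vartheta_j|^2u^2 .
\]
By the inequalities of H\"older and Minkowski, $a_n\int|d\vartheta_j|^2u^2\le\varepsilon_j\bigl(\|\eta_0u\|_{2^*}^2+\|\eta_ju\|_{2^*}^2\bigr)$. The function $\eta_0u$ vanishes wherever $g\ne\delta$. Therefore
\[
E_g(u)\ge(\Lambda-\varepsilon)\|\eta_0u\|_{2^*}^2+\sum_{j\ge1}(\mu+\varepsilon_j)\|\eta_ju\|_{2^*}^2>\mu\sum_{j\ge0}\|\eta_ju\|_{2^*}^2\ge\mu\|u\|_{2^*}^2 .
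\]
Thus $\lambda(\nS^n,g)=\mu$, and the infimum is not attained.
\end{proof}

\end{document}
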